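# Surfaces of three-dimensional topological insulators: minimal conductivity and absence of Anderson localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the surface of a three-dimensional strong topological insulator has Kubo conductivity at least $e^2/\pi h$. This holds for any bounded finite-range disorder that respects time reversal and leaves a mobility gap in the bulk, and the constant is sharp. For chiral systems with winding number $\nu$ the sharp bound is $|\nu|e^2/\pi h$. For independent on-site disorder in the time-reversal invariant case, we also prove that almost surely no eigenfunction with energy in the mobility gap decays exponentially.

## 1. Introduction

The central physical prediction about a three-dimensional topological insulator is that disorder cannot localize its surface, which therefore always conducts [NKR, SRFL]. The conductivity $e^2/\pi h$ is known in physics for a single Dirac cone [LFSG]. By contrast, a recent preprint [O] proves that the ordinary planar Anderson model has pure point spectrum at every disorder.

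**Previous results.** For one-dimensional edges, topology forces absolutely continuous spectrum. This was proved by Bols–Werner [BW] and Bols–Cedzich [BC], and in a mobility gap by Becker–Yang [BY]. Their trace-class arguments are specific to one-dimensional boundaries.

For two-dimensional surfaces, the best results I know say only that certain averaged localization estimates fail.

- Prodan and Schulz-Baldes [PS] exclude the Aizenman–Molchanov bound at the boundary, for complex symmetry classes with a bulk spectral gap.
- Schulz-Baldes and Stoiber [SS, §5.5] exclude strong dynamical localization, also for weak invariants. They point out that this is "not delocalization in the actual sense".
- Stoiber [St] excludes the fractional moment bound at interfaces between mobility-gapped systems with different strong invariants, in all symmetry classes.

These statements leave open whether the surface conductivity can vanish, and whether the surface can have exponentially decaying eigenfunctions. We address both questions.

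### Setting

Let $\mathcal L\subset\mathbb R^3$ be uniformly discrete, for example an arbitrarily rotated lattice. Put $\mathcal L_+=\{x\in\mathcal L:x_3\ge0\}$ and $z(x)=x_1+ix_2$.

The bulk Hamiltonian $H_b$ on $\ell^2(\mathcal L,\mathbb C^N)$ and the half-space Hamiltonian $H$ on $\ell^2(\mathcal L_+,\mathbb C^N)$ are random self-adjoint operators. Their norms are bounded by a deterministic constant, their hopping range is at most $r$, and $H(x,y)=H_b(x,y)$ for $x_3,y_3\ge r$. Write $G(\zeta)=(H-\zeta)^{-1}$ and $G_b(\zeta)=(H_b-\zeta)^{-1}$. We consider two symmetries.

- **Class AII.** Both operators commute with an on-site antiunitary $\Theta$ with $\Theta^2=-1$.
- **Chiral case** (covering AIII, DIII and CI). Both anticommute with $J=\mathrm{diag}(1_{N/2},-1_{N/2})$, and the energy is $E=0$.

The energy $E$ lies in a *mobility gap* if, for some $s\in(0,1)$ and $C,\mu>0$,
$$\mathbb E\|G_b(x,y;E+it)\|^s\le Ce^{-\mu|x-y|}\qquad\text{for all real }t\ne0.\tag{MG}$$
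A spectral gap is a special case.

Let $S=\operatorname{sgn}(H_b-E)$ and $P=(1-S)/2$. With auxiliary Pauli matrices $\gamma_j$, let $\Gamma=\sum_j\gamma_jx_j/|x|$ and $\Pi=(1+\Gamma)/2$. At $x=0$ take $x/|x|=e_3$. The strong bulk invariant is the usual one [GS, PS, St]:
$$\nu=\dim\ker(P\Gamma P|_{\operatorname{Ran}P})\bmod2\quad\text{(AII)},\qquad \nu=\operatorname{Ind}(\Pi u_F\Pi|_{\operatorname{Ran}\Pi})\quad\text{(chiral)}.$$
Here $u_F$ is the lower left block of $S$. In class AII one may equally use $\Pi S\Pi$, since both kernels have half the dimension of $\ker(S\Gamma+\Gamma S)$.

The conductivity of the surface layer of thickness $D$, at level broadening $\eta$, is
$$\sigma(E,\eta,D)=\liminf_{R\to\infty}\frac{\eta^2}{\pi R^2}\sum_{\substack{|z(x)|\le R\\0\le x_3\le D}}\ \sum_y|z(x)-z(y)|^2\,\mathbb E\|G(x,y;E+i\eta)\|_2^2 .$$
Here $\|\cdot\|_2$ is the Hilbert–Schmidt norm. This is the Kubo formula for $(\sigma_{11}+\sigma_{22})/2$ in units of $e^2/h$. Its vanishing as $\eta\to0$ is the standard criterion for absence of diffusion [FS, AG].

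### Results

**Theorem A (minimal conductivity).** *Assume (MG) at $E$, and $|\nu|\ge n$ almost surely. There is a constant $C$ such that*
$$\sigma(E,\eta,D)\ge\frac n\pi-C\eta^s\qquad\text{for }0<\eta\le\tfrac12,\quad D\ge C\log(1/\eta).$$
*The constant $1/\pi$ is optimal for both symmetries.*

No ergodicity or independence is assumed. A slab of thickness $D$ in the bulk conducts only $O(D\eta^s)$, by (MG). So for logarithmic $D$ the bound is due to the surface.

**Corollary (at least diffusive spreading).** *In class AII, suppose that (MG) holds and $\nu=1$ almost surely at each energy of an open interval $\Delta$. For real $g\in C_c^\infty(\Delta)$ put*
$$m_g(\tau)=\liminf_{R\to\infty}\frac1{\pi R^2}\sum_{\substack{|z(x)|\le R\\0\le x_3\le\log^2\tau}}\sum_y|z(x)-z(y)|^2\int_0^\infty e^{-t/\tau}\,\mathbb E\|(e^{-itH}g(H))(x,y)\|_2^2\,\frac{dt}\tau .$$
*Then $\liminf_{\tau\to\infty}m_g(\tau)/\tau\ge2\pi^{-2}\int g^2$.*

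For the second theorem, an *Anderson model* is a class AII system with $N=2$ and $H=H_0+v$ such that:

- $H_0$ is deterministic and periodic under a rank-two lattice $\Lambda$ of translations parallel to the surface;
- the hopping graph of $H_0$ is connected;
- the real potentials $v_x$ are independent, have bounded densities, and have $\Lambda$-periodic laws.

Different orbitals count as different sites. The disorder strength may depend on the depth, and may be arbitrarily large near the surface.

**Theorem B (no Anderson localization).** *Consider an Anderson model. Suppose that (MG) holds and $\nu=1$ almost surely at each energy of an open interval $\Delta$. Then, almost surely, no eigenfunction of $H$ with eigenvalue in $\Delta$ satisfies $\|\psi(x)\|\le Me^{-\alpha|x|}$ for any $M,\alpha>0$.*

I do not prove that the spectrum is purely continuous: eigenfunctions with slower decay are not excluded. The $\mathbb Z_2$ invariant of class CII is not treated.

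**Method.** Four times $\sigma$ is the Dirichlet energy of the unitary $1+2i\eta G(E+i\eta)$. After a cutoff in depth, this unitary carries the bulk index, and a sharp inequality bounds its energy by that index. For Chern numbers the inequality is of Belavin–Polyakov type [BP]. For the $\mathbb Z_2$ index it extends to disordered systems the periodic quantum-metric bound of Yu, Herzog-Arbeitman and Bernevig [YHB]. Dirichlet energies of scattering matrices also appear in [O].

Theorem B rests on a probabilistic Harnack inequality for the Green function. It spreads exponential decay from a positive density of sites to all sites, as in shape theorems for first-passage percolation.

## 2. Locality

In §§2–5 we shift $E$ to $0$, except in the proof of the Corollary. Functions act by multiplication, $\langle x\rangle=1+|x|$, and $\equiv$ means equality modulo compact operators. Let $\iota$ be the inclusion of the half-space and put $A_+=\iota^*A\iota$.

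The Combes–Thomas estimate [AW] and (MG) give
$$\|G(x,y;it)\|\le \frac C{|t|}e^{-c\min(|t|,1)|x-y|},\qquad\mathbb E\|G_b(x,y;it)\|\le C|t|^{s-1}e^{-\mu|x-y|}.\tag{1}$$
The operator $\partial=H_b\iota-\iota H$ has range $r$ and is supported in $|x_3|\le2r$. It satisfies
$$\iota G-G_b\iota=G_b\,\partial\,G.\tag{2}$$

By (1), $tG_b(x,x;it)\to0$ in mean. Hence $0$ is almost surely not an eigenvalue of $H_b$, and $S^2=1$. Put
$$f_\eta(\lambda)=\frac2\pi\arctan\frac\lambda\eta=\frac1\pi\int_{|t|>\eta}\frac{dt}{\lambda-it},\qquad K_b=S-f_\eta(H_b)=\frac1\pi\int_{|t|<\eta}G_b(it)\,dt,$$
with principal values. Then
$$\|K_b\|\le1,\qquad\mathbb E\|K_b(x,y)\|\le C\eta^se^{-\mu|x-y|}.\tag{3}$$
Since $f_1$ is analytic near $\mathbb R$, the case $\eta=1$ gives $\mathbb E\|S(x,y)\|\le Ce^{-c|x-y|}$.

Call a bounded function $h$ on $\mathbb R^3$ *slow* if $|h(x)-h(y)|\le C|x-y|/\langle x\rangle$. Slow functions form an algebra containing the components of $x/\max(|x|,1)$. Put $h_L(x)=h(x/L)$.

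**Lemma 1.** *Suppose $\|A\|\le C$ and $\mathbb E\|A(x,y)\|\le Ce^{-c|x-y|}$. Almost surely, for every slow $h$, the commutator $[A,h]$ is compact and $\|[A,h_L]\|\to0$ as $L\to\infty$.*

*Proof.* The entries with $|x-y|>\langle x\rangle^{1/8}$ are almost surely absolutely summable. Their contribution is trace class and tends to zero by dominated convergence. The rest of $[A,h_L]$ has row and column sums at $x$ bounded by $C\langle x\rangle^{1/2}/(L+|x|)$. Schur's test finishes the proof. ∎

Let $\vartheta(x)\in[0,\pi]$ be the polar angle. Let $\phi=z/|z|$, with $\phi=1$ on the vertical axis. Let $\mathfrak A$ and $\mathfrak A_+$ be the $C^*$-algebras of operators on the full space and the half-space that commute with $x/|x|$ modulo compacts. Almost surely $S,H_b\in\mathfrak A$ and $H\in\mathfrak A_+$. The set
$$\mathfrak I=\{A\in\mathfrak A_+:A\cos\vartheta\equiv0\}$$
is a closed ideal. It contains the indicator of every slab $\{x_3\le D\}$. We use two facts.

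**(a)** *Compression is a unital $*$-homomorphism $\mathfrak A\to\mathfrak A_+/\mathfrak I$.* Indeed,
$$((AB)_+-A_+B_+)\cos\vartheta=\iota^*A(1-\iota\iota^*)[B,\max(\cos\vartheta,0)]\iota\equiv0 .$$

**(b)** *If $A\in\mathfrak A$ and $k$ is continuous with $k(0)=k(\pi)=0$, then $[Ak(\vartheta),\phi]\equiv0$.* This holds because $k(\vartheta)$ and $k(\vartheta)\phi$ are continuous functions of $x/|x|$. On the half-space only $k(0)=0$ is needed. In particular $[A,\phi]\equiv0$ for $A\in\mathfrak I$, since then $A\equiv A(1-\cos\vartheta)$.

## 3. Bulk–boundary correspondence in a mobility gap

Put $A^\sharp=\Theta A^*\Theta^{-1}$ in class AII and $A^\sharp=JA^*J$ in the chiral case. Call $V$ *admissible* if $V^\sharp=V$ and if, modulo compacts, $V$ is unitary and commutes with $\phi$. Define
$$\operatorname{ind}V=\dim\ker(V\phi+\phi V)\bmod2\quad\text{(AII)},\qquad\operatorname{ind}V=\operatorname{Ind}(q\phi+1-q),\ \ q=\tfrac{1+JV}2\quad\text{(chiral)}.$$

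The parity of the kernel dimension is locally constant on each of the following sets [AS, SB]:

- Fredholm operators with $\Theta A^*\Theta^{-1}=A$;
- self-adjoint Fredholm operators that anticommute with a fixed antiunitary involution.

Hence $\operatorname{ind}V$ depends only on the class of $V$ in the Calkin algebra. Lifts can be symmetrized, so it is constant along norm-continuous paths of admissible classes.

**Proposition 2.** *Almost surely, $V_0=-e^{-i\pi S_+}$ is admissible and $\operatorname{ind}V_0=\pm\nu$.*

*Proof.* By (a), $V_0-1\in\mathfrak I$, so $V_0$ is admissible by (b).

*Step 1: passing to the full space.* Work in the Calkin algebra. Put $\vartheta_t=\min((1+t)\vartheta,\pi)$ for $0\le t\le1$. By (b), the path $\cos\vartheta_t+iS\sin\vartheta_t$ is admissible. It starts at $e^{i\vartheta S}$. It ends at the direct sum of $-1$ on the lower half-space, which has index zero, and
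$$-(\cos\beta-iS_+\sin\beta),\qquad\beta=\pi-2\vartheta,$$
on the upper half-space.

By (a), $(S_+^2-1)\beta\equiv0$. So the last class equals $-e^{-i\beta S_+}=V_0e^{2i\vartheta S_+}$. The path $V_0e^{2it\vartheta S_+}$ is admissible by (b). Therefore $\operatorname{ind}V_0=\operatorname{ind}e^{i\vartheta S}$.

*Step 2: class AII.* Put $\theta=P\vartheta P$, $a=\cos\theta$ and $b=\sin\theta\ge0$. We have $e^{-2i\theta}\equiv e^{-i\vartheta}e^{i\vartheta S}$, and the factor $e^{-i\vartheta}$ can be deformed to $1$. Moreover,
$$e^{-2i\theta}\phi+\phi e^{-2i\theta}=2e^{-i\theta}(a\phi a+b\phi b)e^{-i\theta}.$$
So $\operatorname{ind}V_0$ is the parity of $\dim\ker(a\phi a+b\phi b)$. Put
$$\gamma_\phi=\begin{pmatrix}0&\bar\phi\\\phi&0\end{pmatrix},\qquad F'=a\gamma_3+\gamma_\phi b,\qquad F=a\gamma_3+\sqrt b\,\gamma_\phi\sqrt b .$$
The equation $F'(\xi_1,\xi_2)=0$ reads $\phi a\xi_1=-b\xi_2$ and $\phi b\xi_1=a\xi_2$. Since $a^2+b^2=1$, it is equivalent to
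$$(a\phi a+b\phi b)\xi_1=0,\qquad\xi_2=(a\phi b-b\phi a)\xi_1.$$

Next, $F\sqrt b=\sqrt bF'$, so $\sqrt b$ maps $\ker F'$ to $\ker F$. This map is injective because $a^2+b^2=1$. It is also surjective: if $F\xi=0$, then $\xi'=b^{3/2}\xi-a\gamma_3\gamma_\phi\sqrt b\,\xi$ satisfies $\sqrt b\,\xi'=\xi$ and $F'\xi'=0$.

Finally, $F\equiv P\Gamma P+(1-P)\gamma_3$. Both sides are self-adjoint and Fredholm. Both anticommute with the involution $\Theta\otimes\Theta'$, where $\Theta'$ is the antiunitary that reverses the $\gamma_j$. Hence $\dim\ker F$ has parity $\nu$.

*Step 3: the chiral case.* Now put $a=\cos(\vartheta/2)$ and $b=\sin(\vartheta/2)$, and define the isometries
$$I_1=\binom a{-iu_Fb},\qquad I_2=\binom a{\phi b}.$$
Then $\frac12(1+Je^{i\vartheta S})\equiv I_1I_1^*$ and $\Pi=I_2I_2^*$. So $\operatorname{ind}V_0=\operatorname{Ind}(I_1^*\phi I_1)$ and $\nu=\operatorname{Ind}(I_2^*u_FI_2)$. These two indices are opposite, because
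$$\bar\phi\,I_1^*\phi I_1=a^2+b\bar\phi u_F^*\phi u_Fb\equiv(u_F^*I_2^*u_FI_2)^*.\qquad∎$$

## 4. A sharp inequality between index and Dirichlet energy

**Lemma 3.** *Suppose $T^*T\equiv1$, and $\dim\ker(T-w)\ge n$ for all $|w|<1$. Then $\sup_Q\operatorname{Tr}(Q[T,T^*])\ge n$, where $Q$ ranges over finite-rank orthogonal projections.*

*Proof.* Choose distinct $w_j\to0$ and $n$-dimensional subspaces of $\ker(T-w_j)$. Let $Q_j$ project onto the sum of the first $j$ of them. The projections $e_j=Q_{j+1}-Q_j$ have rank $n$ and are mutually orthogonal. So $\|Te_j\|_2^2\to n$.

The range of $Q_j$ is $T$-invariant and contains the range of $(T-w_{j+1})e_j$. Therefore
$$\operatorname{Tr}(Q_j[T,T^*])=\|Q_jT(1-Q_j)\|_2^2\ge\|Q_jTe_j\|_2^2=\|(T-w_{j+1})e_j\|_2^2\to n.\qquad∎$$

**Proposition 4.** *Let $V$ be a random unitary on the half-space that is almost surely admissible with $|\operatorname{ind}V|\ge n$. Suppose that for all $m$ and all $x\neq y$,*
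$$\mathbb E\|V(x,y)\|\le C_m(1+x_3+|x-y|)^{-m}.\tag{4}$$
*Then*
$$\liminf_{R\to\infty}\frac1{\pi R^2}\sum_{|z(y)|\le R}\sum_x|z(x)-z(y)|^2\,\mathbb E\|V(x,y)\|_2^2\ge\frac{4n}\pi.$$

*Proof.* Let $\mathcal C=\{|z|\le R,\ 0\le x_3\le R\}$. Put $\varphi=z/R$ on $\mathcal C$ and $\varphi=\phi$ elsewhere. Define
$$T=\tfrac12(\varphi+V^*\varphi V).$$
Since $T\equiv\phi$, the operator $T-w$ is Fredholm of index zero for $|w|<1$. Its kernel has dimension at least $n$:

- In class AII, $2V(T-w)=V(\varphi-w)+(\varphi-w)V$ is fixed by $\sharp$. Its kernel therefore has parity $\operatorname{ind}V$.
- In the chiral case, $T=q\varphi q+(1-q)\varphi(1-q)$. The two blocks of $T-w$ have indices $\pm\operatorname{ind}V$.

Put $\delta=V^*\varphi V-\varphi=V^*[\varphi,V]$. Both $\varphi$ and $V^*\varphi V$ are normal, so
$$M:=4[T,T^*]=[\varphi,V^*\bar\varphi V]+[V^*\varphi V,\bar\varphi]=\delta^*\delta-\delta\delta^*\le\delta^*\delta .$$
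Lemma 3 now gives
$$4n\le\|[\varphi,V]1_{\mathcal C}\|_2^2+\|M-1_{\mathcal C}M1_{\mathcal C}\|_1.\tag{5}$$

On $\{x_3\le R\}$ we have $\varphi=z/\max(R,|z|)$, which is $R^{-1}$-Lipschitz in $z$. By (4), rows with $x_3>R$ contribute $o(1)$ in expectation to the first term of (5). So the expectation of that term is at most $R^{-2}$ times the double sum in the statement, plus $o(1)$.

It remains to show that the second term has expectation $O(1/R)$. Unitarity of $V$ gives
$$M(x,y)=2i\sum_uV(u,x)^*V(u,y)\operatorname{Im}\big[(\varphi(x)-\varphi(y))\overline{(\varphi(u)-\varphi(y))}\big].$$
The imaginary part is twice the signed area of the triangle with vertices $\varphi(x),\varphi(y),\varphi(u)$. In particular, only distinct $x,y,u$ contribute.

Put $d=1+u_3+|u-x|+|u-y|$. By (4), $\mathbb E[\|V(u,x)\|\|V(u,y)\|]\le C_md^{-m}$. We sum over the triples with $x$ or $y$ outside $\mathcal C$. Those with $d\ge(R+|z(u)|)/4$ contribute $O(1/R)$.

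For each remaining triple, either all three depths are below $R$, or all three values of $|z|$ exceed $R$. So $\varphi=z/\max(R,|z|)$ at all three points. There are two cases.

- *All three points lie outside $\mathcal C$.* The triangle is inscribed in the unit circle. Its area is a quarter of the product of its sides, hence at most $Cd^3|z(u)|^{-3}$. The sum over $|z(u)|>R$ is $O(1/R)$.
- *One point lies inside $\mathcal C$ and another outside.* Then $\big||z(u)|-R\big|\le d$, and the area is at most $d^2/R^2$. This sum is also $O(1/R)$. ∎

## 5. Proof of Theorem A and the Corollary

### The lower bound

Consider the unitaries
$$U=1+2i\eta G(i\eta)=-e^{-i\pi f_\eta(H)},\qquad U_b=1+2i\eta G_b(i\eta)=e^{i\pi K_b}.$$
Localized bulk states prevent $U-1$ from decaying with depth. To cancel them, set
$$\chi=1_{\{x_3>D\}},\qquad K=\chi K_b\chi,\qquad W=e^{-i\pi K/2},\qquad V=WUW.$$
The operator $W$ is the identity on $\{x_3\le D\}$, and we use it on both spaces. Thus
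$$V(x,y)=2i\eta G(x,y;i\eta)\qquad\text{for }x\ne y,\quad x_3,y_3\le D.\tag{6}$$

*The index of $V$.* The path
$$-e^{-i\pi tK/2}\,e^{-i\pi(tf_\eta(H)+(1-t)S_+)}\,e^{-i\pi tK/2},\qquad0\le t\le1,$$
joins $V_0$ to $V$ and is fixed by $\sharp$. Modulo $\mathfrak I$ we have $\chi=1$ and $H=(H_b)_+$. By (a), the path equals $(-e^{-i\pi S})_+=1$ modulo $\mathfrak I$. So it is admissible, and $\operatorname{ind}V=\pm\nu$.

*The deep entries of $V$.* Let $x_3>D$ and $y\neq x$. Put $d=1+(x_3-D)+|x-y|$. We claim that
$$\mathbb E\|V(x,y)\|\le C_m\big(\eta^s+\eta^{-m-5}e^{-cD}\big)d^{-m},\tag{7}$$
with constants independent of $\eta$ and $D$. With $Y=U-(U_b)_+$, we have
$$V(x,y)=(WU_bW)(x,y)+(W\chi YW)(x,y).$$

Expand $WU_bW$ in words in $K$ and $K_b$. The absolute values of the coefficients of the words of length $k$ sum to $(2\pi)^k/k!$. Given $\ell>0$, let $B_0=\{x\}$, and let $B_j$ be the open ball of radius $j\ell/k$ about $x$. In a word of length $k$, insert $1_{B_j}$ after the $j$th factor, for every $j$. This changes the row at $x$ by at most $\sum_j\|1_{B_{j-1}}K_b1_{B_j^c}\|$. By (3), the expected total change is at most
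$$C\eta^s\langle\ell\rangle^3\sum_{k\ge1}\frac{(2\pi)^k}{k!}\,k\,e^{-\mu\ell/2k}\le C_m\eta^s\langle\ell\rangle^{-m}.$$

For $\ell=|x-y|$, the truncated words have zero $(x,y)$ entry. For $\ell=x_3-D$, they do not change when $K$ is replaced by $K_b$, and that replacement turns $WU_bW$ into $1$. These two choices give the first term of (7). The same expansion shows that $\mathbb E\|W(x',y')\|\le C_m\langle x'-y'\rangle^{-m}$.

By (1) and (2),
$$\mathbb E\|Y(x',y')\|\le C\eta^{-1}e^{-cx'_3-c\eta|x'-y'|}.$$
The entries of $W$ and $Y$ are bounded. So the expectation of a product of three entry norms is at most a constant times the geometric mean of their expectations. Summing over the two intermediate sites in $W\chi YW$ gives the second term of (7).

*Conclusion.* Since $V^\sharp=V$, the entries $V(x,y)$ and $V(y,x)$ have the same norms. So (1), (6) and (7) imply (4) for fixed $\eta$ and $D$.

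Take $m=8$ in (7) and $D\ge C\log(1/\eta)$. Then the pairs with at least one point deeper than $D$ contribute at most $C\eta^s$ to the quantity in Proposition 4. By (6), the other pairs contribute $4\sigma$. Hence $4n/\pi\le4\sigma+C\eta^s$. ∎

### Sharpness

On $\mathbb Z^3$, use $\gamma_j$ for spin and Pauli matrices $\rho_j$ for the orbital. Take the Wilson–Dirac model
$$H_b(k)=\sum_{j=1}^3\sin k_j\,\gamma_j\rho_1+\Big(2-\sum_{j=1}^3\cos k_j\Big)\rho_3,\qquad H=(H_b)_+.$$
It is gapped and time-reversal invariant, and it anticommutes with $\rho_2$. Its winding number is $\pm1$ [PS]. Its AII index is $1$, because $\ker\Pi S\Pi=\ker\Pi u_F\Pi\oplus\ker\Pi u_F^*\Pi$.

Let $H(k)$, $k\in[-\pi,\pi)^2$, be the fibers of $H$. Anticommutation gives $H(k)^2\ge\varepsilon^2:=\sin^2k_1+\sin^2k_2$.

At the three zeros of $\varepsilon$ other than $k=0$, the fiber is invertible: it is $2\rho_3$ or $4\rho_3$ plus an operator of norm at most $1$. At $k=0$ the chain decouples into dimers. So $H(0)$ has a two-dimensional kernel, and the rest of its spectrum is $\pm1$.

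Near $k=0$, therefore, $\|1_{\{x_3\le D\}}G\|_2^2\le2/(\varepsilon^2+\eta^2)+CD$. Also $\|G\|^2\le1/(\varepsilon^2+\eta^2)$ and $\|\partial_{k_j}H\|=1$. By Plancherel, for $1\le D\le1/\eta$,
$$\sigma=\eta^2\int\frac{d^2k}{4\pi^2}\sum_{j=1}^2\|1_{\{x_3\le D\}}G(\partial_{k_j}H)G\|_2^2\le\int_{\mathbb R^2}\frac{d^2k}{4\pi^2}\frac{4\eta^2}{(|k|^2+\eta^2)^2}+o(1)=\frac1\pi+o(1).$$
Direct sums give sharpness for every winding number. ∎

This model also gives examples for Theorem B. Treat its two orbitals as separate sites, and add independent potentials that are weak in the bulk and of any strength in finitely many surface layers.

### Proof of the Corollary

Put $\eta=1/2\tau$ and $D=\log^2\tau$. Let $\sigma_g(E)$ be defined like $\sigma$, with $Gg(H)$ in place of $G$. Plancherel's theorem and Fatou's lemma give $m_g(\tau)\ge\frac{2\tau}\pi\int\sigma_g(E)\,dE$.

Fix $E\in\Delta$, and let $k(\lambda)=(g(\lambda)-g(E))/(\lambda-E)$. This function is smooth, so $[z,k(H)]$ is bounded. With $G=G(E+i\eta)$,
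$$[z,Gg(H)]=[z,G]\big(g(E)+i\eta k(H)\big)+(1+i\eta G)[z,k(H)].$$
Hence $\sqrt{\sigma_g}\ge(|g(E)|-C\eta)\sqrt\sigma-C\eta\sqrt D$. Theorem A gives $\liminf_{\tau\to\infty}\sigma_g(E)\ge g(E)^2/\pi$. A second use of Fatou's lemma completes the proof. ∎

## 6. Proof of Theorem B

We use four standard facts.

**(F1)** *Spectral averaging* [AW]. Fix all potentials except $v_o$, and fix a Lebesgue null set $\mathcal Z$. Then $1_{\mathcal Z}(H)1_o=0$ for almost every $v_o$.

**(F2)** *Weak $L^1$ bound* [AW]. Let $G'$ be the resolvent of the restriction of $H$ to a set containing the finite set $\mathcal F$. Then $\mathbb P(\|1_{\mathcal F}G'(\zeta)1_{\mathcal F}\|>K)\le C_{\mathcal F}/K$. This is the weak $L^1$ bound for Borel transforms, applied to a common shift of the potentials on $\mathcal F$.

**(F3)** *Polynomial sublevel sets* [CW]. Suppose a polynomial of degree at most $d$ has a coefficient of modulus $1$. Then the set where its modulus is at most $\delta$ meets a fixed cube in measure at most $C\delta^{1/d}$.

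**(F4)** *Hardy space bounds* [Du]. A matrix element $m(\zeta)$ of a resolvent between unit vectors has boundary values almost everywhere. With $\mathsf P_\zeta$ the Poisson measure,
$$\log|m(\zeta)|\le\int\log|m|\,d\mathsf P_\zeta,\qquad\int|m|^{1/2}d\mathsf P_\zeta\le C(\operatorname{Im}\zeta)^{-1/2}.$$

Time reversal gives $\|G(x,y;\zeta)\|=\|G(y,x;\zeta)\|$. Since $N=2$, it also makes every nonzero block $H(x,y)$ a multiple of a unitary. For real $\lambda$, write $G(x,y;\lambda)$ for the boundary value from above.

### Step 1: reduction to the Green function

It suffices to prove the following.

> **Claim.** For each site $o$ and almost every pair $(\lambda,\omega)$ with $\lambda\in\Delta$, the function $G(\cdot,o;\lambda)$ does not decay exponentially.

The reduction follows Simon and Wolff [SW]. Fix typical potentials away from $o$. By the Claim there is a value $v'_o$ such that the resulting operator $H'$ has an exponentially decaying Green function at $o$ only for a null set $\mathcal Z$ of energies in $\Delta$. Add the eigenvalues of $H'$ to $\mathcal Z$.

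Suppose $v_o\ne v'_o$, and $H\psi=\lambda\psi$ with $\lambda\in\Delta$, $\psi(o)\ne0$ and $\psi$ exponentially decaying. If $\lambda$ is not an eigenvalue of $H'$, then
$$(v'_o-v_o)(H'-\lambda-it)^{-1}1_o\psi\to\psi\qquad(t\downarrow0).$$
The same holds for $\Theta\psi$, and the vectors $\psi(o),\Theta\psi(o)$ span $\mathbb C^2$. So $\lambda\in\mathcal Z$ in either case. By (F1), this occurs only for a null set of $v_o$.

Now suppose the Claim fails. Then there are $M,\alpha>0$ and a bounded set $\mathcal E\subset\Delta$ of positive measure with the following property. For each $\lambda\in\mathcal E$, all boundary values exist almost surely, and the site $o$ is good with positive probability. Here $u$ is *good* if
$$\|G(u,y;\lambda)\|\le Me^{-\alpha|u-y|}\qquad\text{for all }y.$$
Fix a surface layer $\mathcal S=\{x\in\mathcal L_+:x_3\le r_0\}$ that contains $o$, with $r_0\ge2r$.

### Step 2: a Harnack inequality

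Let $\mathcal N$ be the set of neighbors of a site $u$ in the hopping graph. Let $\mathcal Y$ be a finite set disjoint from $\mathcal N\cup\{u\}$, and put $\Psi(x)=1_xG(\zeta)1_{\mathcal Y}$. We claim that for $u'\in\mathcal N$,
$$\mathbb P\big(\|\Psi(u')\|_2>K\|\Psi(u)\|_2\big)\le CK^{-c}.\tag{8}$$
The bound is uniform in $\mathcal Y$, in bounded $\zeta$ with $\operatorname{Im}\zeta>0$, and in $u$ of bounded depth. By Fatou's lemma it then holds at $\zeta=\lambda\in\mathcal E$.

The Schur complement formula gives
$$1_{\mathcal N}G1_{\mathcal N}=(v_{\mathcal N}-\Xi)^{-1},\qquad\Psi|_{\mathcal N}=(v_{\mathcal N}-\Xi)^{-1}b,$$
where $\Xi$ and $b$ do not depend on $v_{\mathcal N}$. The equation at $u$ reads
$$\sum_{j\in\mathcal N}H(u,j)\Psi(j)=(\zeta-H(u,u))\Psi(u).$$
Multiply its left side by $\det(v_{\mathcal N}-\Xi)$. The result is a matrix-valued polynomial $p(v_{\mathcal N})$ whose homogeneous part of degree $2|\mathcal N|-1$ is
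$$\sum_{j\in\mathcal N}v_j\prod_{i\ne j}v_i^2\;H(u,j)b_j .$$
The blocks $H(u,j)$ are invertible, so $p$ has a coefficient of norm at least $c\|b\|_2$.

Apply (F3) to $p$ composed with a norming functional for that coefficient, conditionally on the other potentials. Apply (F2) to $H$ and to its restriction to $\mathcal N^c$. Outside an event of probability $CK^{-c}$ we get
$$\|b\|_2\le K\|p(v_{\mathcal N})\|_2,\qquad\|(v_{\mathcal N}-\Xi)^{\pm1}\|\le K.$$
Then $\|\Psi(u')\|_2\le K^2\|p(v_{\mathcal N})\|_2\le CK^{2+2|\mathcal N|}\|\Psi(u)\|_2$. This proves (8), with a smaller exponent $c$.

### Step 3: decay from every surface site

Fix $\lambda\in\mathcal E$ and $\epsilon\in\{\frac12,\frac13,\dots\}$. We show that, with probability tending to one as $L\to\infty$,
$$\|G(u,y;\lambda)\|\le e^{-\alpha\epsilon L/4}\quad\text{whenever }u\in\mathcal S,\ |u|\le L/\epsilon,\ \epsilon L\le|u-y|\le2\epsilon L.\tag{9}$$

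Cover the relevant part of $\mathcal S$ by $C_\epsilon\delta^{-2}$ squares $\mathcal Q$ of side $\delta L$, where $\delta\le\epsilon/4$. For each square put
$$\mathcal Y=\{y:\epsilon L/2\le\operatorname{dist}(y,\mathcal Q)\le2\epsilon L\},\qquad w(u)=\log\big(\|1_uG(\lambda)1_{\mathcal Y}\|_2+e^{-\alpha\epsilon L}\big).$$

By periodicity and connectedness, any $u,u'\in\mathcal Q$ are joined by a hopping path of at most $C|u-u'|$ steps that stays within bounded distance of $\mathcal Q$. Applying (8) in both directions along the path gives
$$\|w(u)-w(u')\|_{L^4(\mathbb P)}\le C|u-u'|.$$
Now chain along nets in $\mathcal Q$ of spacing $2^{-j}\delta L$, which have at most $C4^j$ points. This gives
$$\|\operatorname{osc}_{\mathcal Q}w\|_{L^4(\mathbb P)}\le C\sum_{j\ge0}4^{j/4}2^{-j}\delta L\le C\delta L .$$
So the probability that some square has oscillation above $\alpha\epsilon L/5$ is at most $C_\epsilon\delta^2$.

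By ergodicity under $\Lambda$, every square contains a good site with probability tending to one. At a good site, $w\le-\alpha\epsilon L/2+O(\log L)$. Letting $L\to\infty$ and then $\delta\to0$ proves (9).

### Step 4: complex energies

Choose integers $L_k\to\infty$ such that, for almost every $(\lambda,\omega)$ with $\lambda\in\mathcal E$ and for every $\epsilon$, the bound (9) holds for all large $k$. From now on $L=L_k$.

Fix $\epsilon$ and a typical $\omega$. Let $\mathcal E_j$ be the set of $\lambda\in\mathcal E$ for which (9) holds for all $k\ge j$. Almost every $E\in\mathcal E$ is a density point of some $\mathcal E_j$. For such $E$,
$$\inf_{0<t\le1}\mathsf P_{E+it}(\mathcal E_j)>0.$$
By (F4) and Jensen's inequality, $\int\log^+|m|\,d\mathsf P_{E+it}\le\log(C/t)$ for $0<t\le1$. So (F4) yields $\kappa>0$ with
$$\|G(u,y;E+it)\|\le C|t|^{-1}e^{-\kappa L}$$
for the pairs in (9). The bound extends to $t>1$ by Combes–Thomas, and to $t<0$ by symmetry.

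Let $\chi_u$ be the indicator of $\{y:|y-u|\ge\frac32\epsilon L\}$. Then $1_uG\chi_u=1_uG[\chi_u,H]G$, and the commutator is supported in the shell of (9). After decreasing $\kappa$, for large $L$ we obtain
$$\|1_uG(E+it)\chi_u\|\le t^{-2}e^{-\kappa L}\qquad\text{for }t\ne0,\ u\in\mathcal S,\ |u|\le L/\epsilon.\tag{10}$$

### Step 5: the half-space Fermi projection is local at scale $L$

Put $\eta=L^{-5}$, and let $B$ be the ball of radius $L/2\epsilon$ about the origin. The spectral theorem gives
$$\int\|1_B(\operatorname{sgn}-f_\eta)(H-E)\|_2^2\,dE\le C_\epsilon L^3\eta,$$
which is summable in $L$. So the integrand tends to zero for almost every $E$. The same holds for $H_b$.

By Fubini, we can fix $E\in\mathcal E$ such that, almost surely, these limits and (10) hold for every $\epsilon$, and $E$ is not an eigenvalue of $H$. Shift $E$ to $0$ and put
$$\Sigma=\operatorname{sgn}H,\qquad Z=\Sigma-S_+ .$$
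Then $\Sigma^2=1$. By (2), up to $o(1)$ in norm, $1_BZ$ is the operator whose row at $x\in B$ is
$$\frac1\pi\int_{|t|>\eta}\sum_{u',u}G_b(x,u';it)\,\partial(u',u)\,1_uG(it)\,dt .$$

By (1), the terms with $|x-u'|\ge\epsilon L$ have expected total norm at most $C_\epsilon L^8e^{-\mu\epsilon L/2}$. This is summable in $L$, so almost surely they can be discarded. In the remaining terms, $x_3\le2\epsilon L$ and $|u|\le L/\epsilon$. By (10) we can also discard the columns $y$ with $|y-x|\ge3\epsilon L$. Thus, almost surely,
$$1_BZ=Z_L+o(1),\qquad Z_L(x,y)=0\ \text{ unless }\ x_3\le2\epsilon L\ \text{ and }\ |x-y|\le3\epsilon L.\tag{11}$$
In particular $\|Z_L\|\le2+o(1)$.

An operator $A$ of range $\ell$ satisfies $\|[A,h]\|\le C\ell\operatorname{Lip}(h)\|A\|$. To see this for real $h$, round $h$ to multiples of $\ell\operatorname{Lip}(h)$ and note that $A$ is block tridiagonal for the level sets.

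Since $\epsilon$ is arbitrarily small, (11) therefore implies the following. For slow $h$ and compactly supported slow $g$,
$$\|g_L[Z,h_L]\|\to0,\qquad\text{and}\qquad\|g_Lh_LZ\|\to0\ \text{ if }h=0\text{ on }\{x_3=0\}.\tag{12}$$

### Step 6: the index vanishes

Choose a real, compactly supported Lipschitz function $g$ that equals $1$ on the unit ball. Put
$$A=S_++g_LZg_L,\qquad V=-e^{-i\pi A}.$$
The operator $A-S_+$ has finite rank and commutes with $\Theta$. So $\operatorname{ind}V=1$ for every $L$, by Proposition 2.

Now work in the $C^*$-algebra of bounded operator sequences indexed by $L$, modulo sequences that tend to zero in norm. Write $h$ for the sequence $(h_L)$. By Lemma 1 and (12), both $S_+$ and $A$ commute with all slow functions. On the half-space, $1=h_1+h_2^2+h_3^2$ for the slow functions
$$h_1=\max(1-|x|^2,0),\qquad h_2=\frac{\max(x_3,0)}{\max(|x|,1)},\qquad h_3=\frac{|z|}{\max(|x|,1)}.$$

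By (12), $h_1A=h_1\Sigma$. Hence $h_1A^2h_1=h_1^2$, and so $(A^2-1)h_1=0$.

By (12) again, $h_2A=h_2S_+$. Hence, by Lemma 1,
$$(1-A^2)h_2=(1-S_+^2)h_2=\iota^*S(1-\iota\iota^*)[S,h_2]\iota=0 .$$

Now $V-1$ equals $A^2-1$ times an entire function of $A$. So $V-1=(V-1)h_3^2$. The function $\phi$ is scale invariant and $h_3^2\phi$ is slow. It follows that $V$ commutes with $\phi$ in the quotient algebra, that is, $\|[V,\phi]\|\to0$.

For large $L$ the operator $V\phi+\phi V$ is therefore invertible, so $\operatorname{ind}V=0$. This contradiction proves the Claim, and with it Theorem B. ∎
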